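\documentclass[10pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\hub}{\mathsf{hub}}
\newcommand{\att}{\mathsf{att}}
\newcommand{\tw}{\mathsf{tw}}

\title{\bf Computing the graph minor decomposition in linear time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We give a deterministic algorithm that, for every fixed non-planar graph $H$, computes the Robertson--Seymour decomposition of an $n$-vertex $H$-minor-free graph in time $\Oc(n)$. The output is a tree decomposition of bounded adhesion together with, for every torso, its apex vertices, its vortices with their path decompositions, and a drawing of the rest in a surface where $H$ does not embed. All structural bounds are polynomial in the size of $H$. The best previous running time was $n^{1+o(1)}$.

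Our technique describes an almost-embedding by constant-size labels. We show that a subgraph with $b$ boundary vertices can be replaced by one with $\Oc(b)$ vertices, so that labels found after the replacement can be translated back without looking at the rest of the graph. Almost-embeddings then only have to be searched for in graphs of constant size.
\end{abstract}

\section{Introduction}

The \textsl{Graph Minor Structure Theorem} of Robertson and Seymour \cite{RS16} describes the graphs that exclude a fixed non-planar graph $H$ as a minor. Each of them has a tree decomposition of bounded adhesion whose torsos can be drawn, apart from boundedly many apex vertices and vortices, in a surface where $H$ does not embed. The theorem is the usual route for carrying an algorithm from planar graphs to all proper minor-closed classes. Examples are approximation schemes \cite{Gro,DHK05} and contraction decompositions \cite{DHK11}. Such algorithms need the decomposition itself, so they cannot be faster than the procedure that finds it.

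\paragraph{The running time issue.}
Tree decompositions of bounded width and embeddings in a fixed surface have been computable in linear time since the 1990s \cite{Bod,Moh}. Progress on the full structure has been slower. Demaine, Hajiaghayi, and Kawarabayashi \cite{DHK05} gave a polynomial algorithm whose exponent depends on $H$. Kawarabayashi and Wollan \cite{KW} obtained cubic time, and Grohe, Kawarabayashi, and Reed \cite{GKR} obtained quadratic time. Gorsky, Seweryn, and Wiederrecht \cite{GSW} proved that all bounds in the theorem can be made polynomial in $|V(H)|$. Their deterministic algorithm takes time $\Oc(n^3m\log n)$ on graphs with $n$ vertices and $m$ edges. Very recently, Hajiaghayi and JafariRaviz \cite{HJ} reached time $n^{1+o(1)}$, with computable structural bounds, by building on the rooted minor algorithm of Korhonen, Pilipczuk, and Stamoulis \cite{KPS}.

Our point of departure is the work of Golovach, Kolliopoulos, Stamoulis, and Thilikos \cite{GKST}, who implemented the irrelevant vertex technique in linear time on graphs of bounded genus. They name a linear-time construction of the decomposition as the missing tool for going beyond surfaces, and they regard it as currently out of reach.

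\paragraph{Our result.}
We compute the decomposition of every $H$-minor-free graph deterministically in linear time (Theorem~\ref{main}). The output includes all drawings and vortex decompositions, every surface excludes $H$, and the structural bounds are polynomial in $|V(H)|$. Thus every algorithm that needs only linear time once the decomposition is given now runs in linear time. Unlike \cite{GKR,HJ}, we take $H$-minor-freeness as a promise and do not search for a model of $H$. The constant in the running time is computable from $H$ but very large.

\paragraph{Our technique.}
We never search for a handle or a vortex in a large graph. We cut the graph into pieces of constant size and small total boundary, shrink all of them, and repeat. When a constant-size graph is left, we find an almost-embedding by exhaustive search and undo the replacements. The main work is to design replacements that can be undone with \emph{no} loss in the number of apices, the genus, or the vortex bounds, since any loss would accumulate over $\Theta(\log n)$ rounds. This yields one balanced bag in linear time, and hence the decomposition in time $\Oc(n\log n)$. To remove the logarithm, we run the recursion on a compressed copy of the graph and undo each compression only once.

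\paragraph{Related work.}
Combining logic with the deletion of vertices from flat walls in order to compute almost-embeddings is due to \cite{GKR}. Replacing subgraphs by smaller equivalent ones, and translating solutions back, is the method of graph reduction \cite{ACPS,BvA} and protrusion replacement \cite{BFL}. Baste, Sau, and Thilikos \cite{BST} proved that representatives for minor containment have size linear in their boundary. Our Lemma~\ref{linear} is an analogue of their result for almost-embeddings. A recursion that balances both the interior and the boundary appears in \cite{HJ}. The fact that a vortex cannot be spread over a large grid is used in \cite{TW,HJ}. The genus count in Lemma~\ref{insulation} adapts a classical argument on nested cycles \cite{Tho,MT}. Paths that follow the boundary of a vortex appear in \cite{DKMW}, and table lookup for very small instances is a standard device \cite{GT}.

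\section{Formal presentation of the result}

Throughout, $H$ is a non-planar graph on $t$ vertices. Constants, including those in $\Oc(\cdot)$, are computable functions of $H$. We use a word RAM with words of logarithmic size, and we write $[k]=\{1,\dots,k\}$.

\subsection{Basic concepts on graphs}

Graphs are finite and simple, and $|G|=|V(G)|$. We write $N(X)$ for the set of vertices outside $X$ with a neighbor in $X$. A \emph{separation} is a pair $(L,R)$ of sets covering the vertices, with no edge between $L\setminus R$ and $R\setminus L$. Its \emph{order} is $|L\cap R|$. Minor models, walls, tangles, and tree and path decompositions are defined as usual. The \emph{adhesion} of a tree decomposition is the largest size of an intersection of adjacent bags. The \emph{torso} of a bag is the graph it induces, with all its intersections with adjacent bags made into cliques. Recall that an $H$-minor-free graph $G$ has $\Oc(|G|)$ edges.

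\paragraph{Embeddings.}
A closed surface is \emph{admissible} if $H$ does not embed in it. There are finitely many admissible surfaces, and their Euler genus is at most $g:=t^2$. Let $\Ec$ be the minor-closed class of graphs that embed in an admissible surface.

A drawing in an admissible surface induces, through its rotation system, a 2-cell embedding of each component of each subgraph. For a given subgraph, the connected sum of these surfaces is a connected summand of the original surface, so it is admissible. We always work with these induced embeddings, and we call a cycle \emph{facial} if it bounds one of their faces. Pasting a graph drawn in a disk into such a face preserves membership in $\Ec$.

\begin{observation}\label{cutting}
In a 2-cell embedded connected graph, take $j$ disjoint induced non-facial cycles with no edges between them. If deleting their vertices leaves a non-empty connected graph, then the Euler genus of its induced embedding is smaller by at least $j$.
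\end{observation}

Indeed, each side of each cycle sends an edge to the remaining graph, so cutting along all the cycles leaves the surface connected.

\paragraph{Almost-embeddings.}
A \emph{$\kappa$-almost-embedding} of $G$ in a surface $\Sigma$ consists of a set $A$ of at most $\kappa$ \emph{apices} and subgraphs with $G-A=G_0\cup G_1\cup\dots\cup G_v$, where $v\le\kappa$, such that:
\begin{itemize}
\item $G_0$ is drawn in $\Sigma$, and the \emph{vortices} $G_1,\dots,G_v$ are pairwise disjoint;
\item there are disjoint closed disks $\Delta_1,\dots,\Delta_v$, where $\Delta_i$ meets the drawing exactly in the vertices of $G_0\cap G_i$, say $\omega_1,\dots,\omega_m$, which lie on its boundary in this order;
\item $G_i$ has a path decomposition $(B_1,\dots,B_m)$ of width at most $\kappa$ with $\omega_j\in B_j$ for all $j$.
\end{itemize}

\subsection{Formal description of our result}

\begin{theorem}\label{main}
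There are a polynomial $\kappa$, a computable function $f$, and a deterministic algorithm that, given a non-planar graph $H$ on $t$ vertices and an $n$-vertex $H$-minor-free graph $G$, outputs
\begin{itemize}
\item a tree decomposition of $G$ of adhesion at most $\kappa(t)$, and
\item for every torso, a $\kappa(t)$-almost-embedding in a surface where $H$ does not embed.
\end{itemize}
The algorithm runs in time $f(H)\cdot n$.
\end{theorem}

For planar $H$ the treewidth of $G$ is bounded, and Bodlaender's algorithm \cite{Bod} applies.

\subsection{Outline of the proof of Theorem~\ref{main}}

\paragraph{Charts.}
A \emph{chart} describes one bag and the structure of its torso. It records the apices, the vortices, and the boundary order of each vortex, but no drawing. We store each boundary order as a walk in $G$ that visits every vertex at most three times. A chart then becomes a labeling over a finite alphabet whose validity is expressible in monadic second-order logic (MSO). The drawings can be recovered from it in linear time (Section~\ref{sec:charts}).

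\paragraph{Reductions.}
Consider a piece of the graph with $b$ boundary vertices. If its treewidth is much larger than $\sqrt b$, it contains a large flat wall away from the boundary, and we delete a central vertex of this wall. A chart of the smaller graph may have apices or vortices inside the wall. We show that they can be removed, and the vertex restored, by changing labels only near the wall. Large pieces of bounded boundary and treewidth are shrunk using MSO types. Together the two rules leave $\Oc(b+1)$ vertices (Section~\ref{sec:reduce}). The topological facts needed for the first rule are in Section~\ref{sec:three}.

\paragraph{The algorithm.}
Applying the reductions to many constant-size pieces at once halves the graph, which gives a balanced chart in linear time (Section~\ref{sec:one}). In Section~\ref{sec:tree} we compress the graph to size $\Oc(n/\log n)$ and run a balanced recursion on the compressed graph.

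\section{Embedding graphs up to 3-separations}\label{sec:three}

Let $J$ be a graph and $Q\subseteq V(J)$. The components of $J-Q$ are the \emph{pockets} of $Q$. The set $Q$ is \emph{3-bounded} if every pocket has at most three neighbors. The graph $\hub(J,Q)$ is obtained from $J[Q]$ by adding one vertex, called a \emph{hub}, for each distinct non-empty neighborhood of a pocket, and joining it to that neighborhood. Several pockets may share a hub. We call $Q$ a \emph{witness} for $J$ if it is 3-bounded and $\hub(J,Q)\in\Ec$.

\begin{observation}\label{star}
Let $x$ be a vertex of degree at most three in a drawn graph. Close to the edges at $x$, one can add all edges between neighbors of $x$, and a new vertex with neighborhood $Y$ for every proper subset $Y$ of $N(x)$. One can also add a new vertex adjacent to $x$ and to any two of its neighbors.
\end{observation}

\subsection{Changing a witness}

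\begin{lemma}\label{minor}
Let $Q$ be a witness for $J$ and let $J'$ be a minor of $J$. The vertices of $J'$ whose branch sets meet $Q$ form a witness for $J'$.
\end{lemma}

\begin{proof}
Consider one operation at a time. A deletion replaces pockets by pockets with the same or smaller neighborhoods. So does the contraction of an edge with an end in a pocket $F$, which may also create edges inside $N(F)$. Observation~\ref{star} covers these cases. After contracting an edge $e$ of $J[Q]$, the hub graph is a subgraph of $\hub(J,Q)/e$.
\end{proof}

\begin{lemma}\label{replace}
Suppose that $J$ has a witness containing $M$. Let $F$ be a connected set, disjoint from $M$, with at most three neighbors. Let $J'$ be obtained from $J-F$ by gluing an arbitrary graph along $N(F)$. Then $J'$ has a witness containing $M$.
\end{lemma}

\begin{proof}
By Lemma~\ref{minor} we may assume that $F$ is a single vertex $x$. Let $Q\supseteq M$ be a witness. If $x$ lies in a pocket, then all new pockets and all new edges within $Q$ attach to the neighborhood of that pocket. Then $Q$ is a witness for $J'$ by Observation~\ref{star}. So it suffices to remove $x$ from $Q$.

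Suppose that a hub $h$ is adjacent to $x$ and that its pockets contain exactly one neighbor $y$ of $x$. Add $y$ to $Q$ and draw it in place of $h$. The new hubs have their neighbors in $\{y\}\cup N(h)\setminus\{x\}$, so they can be added by Observation~\ref{star}. Repeat this while possible. At the end, either all neighbors of $x$ are in $Q$, or $x$ is adjacent to exactly one hub $h$ and to at most one vertex of $Q$. In both cases $Q\setminus\{x\}$ is a witness. In the first case $x$ itself serves as the new hub, and in the second we contract $xh$.
\end{proof}

The next lemma lets us find a witness without knowing any drawing.

\begin{lemma}\label{minimal}
If $J$ has a witness containing $M$, then every inclusion-minimal 3-bounded set $Q\supseteq M$ is a witness.
\end{lemma}

\begin{proof}
Let $J'$ be $\hub(J,Q)$ with the neighborhood of every hub made into a clique. By Lemma~\ref{replace}, applied to each pocket in turn, $J'$ has a witness $Q'\supseteq M$. Suppose that a pocket $F$ of $Q'$ meets $Q$. The hubs are simplicial in $J'$, so $F\cap Q$ is connected in $J'[Q]$, and it has at most three neighbors there. Then $Q\setminus F$ is 3-bounded in $J$ and contains $M$, contrary to minimality. Hence $Q\subseteq Q'$. It follows that $\hub(J',Q')$ is isomorphic to $J'$, so $J'\in\Ec$.
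\end{proof}

\subsection{Restoring the inside of a disk}

From now on, $s:=g+5$.

\begin{lemma}\label{insulation}
Let $J_0$ be a connected subgraph of $J$ drawn in a closed disk. Suppose that it contains disjoint nested cycles $D_0,\dots,D_s$, where $D_s$ is the boundary of the disk, and seven disjoint $D_0$--$D_s$ paths. Suppose also that $J_0$ contains all edges of $J$ incident with $V(J_0)\setminus V(D_s)$. Let $I$ be the set of vertices drawn strictly inside $D_0$, and let $M\subseteq V(J)\setminus V(J_0)$. If $J-I$ has a witness containing $M$, then so does $J$.
\end{lemma}

\begin{proof}
For $0\le l<s$, choose a cycle $C_l$ strictly inside $D_{l+1}$ whose disk contains the disk of $D_l$ and is maximal. These cycles are disjoint and nested, and each meets all seven paths. Let $O_l$ be the vertex set of the component of $J-V(C_l)$ containing $D_s$. It contains $D_{l+1}$ and all later cycles. Let $I_l$ be the set of the other vertices in the component of $J$ containing $J_0$. By maximality, $J[I_l]$ has no path drawn outside $C_l$ that joins two vertices of $C_l$. So the parts of $J[I_l]$ outside $C_l$ hang at single vertices and can be redrawn inside. Thus $J[I_l]$ has a drawing in a disk bounded by $C_l$.

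Let $Q\supseteq M$ be a witness for $J-I$. If a pocket contains some $C_l$, then $Q\setminus I_l$ is a witness for $J$, because that pocket absorbs $I_l$ and gains no neighbor. So assume that every $C_l$ meets $Q$. A pocket has a neighbor on each $C_l$ that it meets, so it meets at most three of these cycles. Consequently no pocket contains one of the seven paths, and a pocket together with its neighbors meets at most three of the paths. It follows that every $C_l$ has at least three vertices in $Q$, since otherwise it would meet at most six of the paths.

Let $\Gamma$ be $\hub(J-I,Q)$ with all hub neighborhoods made into cliques, drawn in an admissible surface. The vertices of $Q$ on $C_l$, in their cyclic order, form a cycle $T_l$ of $\Gamma$. For $l\le s-2$, call a pocket \emph{$l$-outer} if it has a neighbor in $O_l$. Let $W_l$ consist of $Q\cap O_l$ and the hubs of the $l$-outer pockets. Let $K_l$ consist of $T_l$, $\Gamma[W_l]$, and the edges between them. Both $K_l$ and $\Gamma[W_l]$ are connected, $T_l$ is induced in $K_l$, and $K_{l+1}\subseteq\Gamma[W_l]$. By Observation~\ref{cutting}, the Euler genus drops at each $l$ for which $T_l$ is not facial in $K_l$. Hence $T_l$ is facial in $K_l$ for some $l\in\{3,\dots,g+3\}$. Fix this $l$.

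No $l$-outer pocket is adjacent to $I$ in $J$, since it would meet $C_0,\dots,C_3$. No $l$-outer pocket has a neighbor in $I_l\setminus V(C_l)$ either. Otherwise it would meet $C_l$ and have two further neighbors on $C_l$, four in total.

Let $Q'$ be obtained from $Q$ by adding all vertices of $I_l$ that lie in no $l$-outer pocket. Every vertex of $O_l\setminus Q$ lies in an $l$-outer pocket. So, in the component of $J$ under consideration, the pockets of $Q'$ are the $l$-outer pockets, with unchanged neighborhoods. The hub graph of this component is a subgraph of $K_l\cup J[I_l\cap Q']$, and these two graphs share only $V(T_l)$. Paste the disk drawing of $J[I_l\cap Q']$ into the face bounded by $T_l$. This shows that $Q'$ is a witness for $J$.
\end{proof}

\section{Describing almost-embeddings by charts}\label{sec:charts}

\subsection{Charts}

Let $A$ and $Q$ be disjoint vertex sets of a graph $G$. We call the vertices of $Q$ \emph{ground vertices} and the components of $G-(A\cup Q)$ \emph{pockets}. A \emph{bridge} is a pocket or an edge of $G[Q]$. The \emph{attachments} of an edge are its ends, and those of a pocket $F$ are the vertices of $\att(F):=N(F)\cap Q$. The \emph{ladder} on a sequence $\omega_1,\dots,\omega_m$ is a $3\times m$ grid whose first row is this sequence and whose other vertices are new. The integer $k\ge3$ below is fixed by Lemma~\ref{exist}.

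\begin{definition}
A \emph{chart} of $G$ consists of disjoint sets $A$ and $Q$, disjoint sets $X_1,\dots,X_k\subseteq Q$, linearly ordered sets $\Omega_i\subseteq X_i$, and a \emph{type} in $\{0,\dots,k\}$ for every bridge, such that:
\begin{itemize}
\item[\rm(C1)] $|A|\le k$.
\item[\rm(C2)] A bridge of type $i\ge1$ has all its attachments in $X_i$. A bridge of type $0$ has at most three attachments, all in $Q_0:=Q\setminus\bigcup_i(X_i\setminus\Omega_i)$.
\item[\rm(C3)] Let $V_i$ be the graph on $X_i$ in which the attachments of each bridge of type $i$ form a clique. For every initial segment $\Omega'$ of $\Omega_i$, the graph $V_i$ has a separation $(L,R)$ of order at most $k$ with $\Omega'\subseteq L$ and $\Omega_i\setminus\Omega'\subseteq R$. Moreover, $V_i$ together with the edges joining consecutive elements of $\Omega_i$ has pathwidth at most $k$.
\item[\rm(C4)] The \emph{surface graph} consists of $Q_0$, the bridges of type $0$ with their edges to $Q_0$, and a ladder on each $\Omega_i$. The set formed by $Q_0$ and the ladder vertices is a witness for it.
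\end{itemize}
The chart is \emph{guided} if each non-empty $\Omega_i$ comes with a walk in $G$ that visits every vertex at most three times and has $\Omega_i$ as a distinguished subsequence.
\end{definition}

A pocket has at most $k+1$ attachments, and thus at most $p:=2k+1$ neighbors. The walks only store the orders and may run anywhere in $G$.

Two charts, possibly of different graphs, \emph{agree on} a common vertex set $U$ if two conditions hold. First, they have the same apices and the same ground vertices in $U$. Second, for every other vertex $x\in U$, the two pockets containing $x$ have the same vertices in $U$ and the same attachments in $U$.

The following lemma is our only use of the structure theorem. We prove it in Appendix~\ref{app}.

\begin{lemma}\label{exist}
There is $k=t^{\Oc(1)}$, with an absolute exponent, such that every $H$-minor-free graph with non-negative vertex weights of total $W$ has a guided chart in which every pocket has weight at most $2W/3$.
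\end{lemma}

\paragraph{Labelings.}
A \emph{labeling} assigns letters of a fixed finite alphabet to vertices and to vertex--edge incidences.

\begin{lemma}\label{mso}
Guided charts can be encoded by labelings so that decoding takes linear time and a fixed MSO sentence, with edge set quantifiers, says that a labeling encodes a guided chart.
\end{lemma}

\begin{proof}
A vertex records the sets of the chart that contain it, or the type of its pocket. An edge of $G[Q]$ records its type. For each walk, name the visits to each vertex by distinct numbers in $[3]$. An edge records which visits at its ends it joins, and in which direction. A vertex of $\Omega_i$ records its distinguished visit.

Each walk is thus a directed path on $V(G)\times[3]$, and the order of $\Omega_i$ is defined by reachability along this path. The graphs in (C3) and the hub graph in (C4) are then obtained by MSO transductions \cite{CE}. The condition on separations is an MSO condition. So are bounded pathwidth and embeddability in a fixed surface, as both have computable finite lists of excluded minors \cite{Lag,MT}.
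\end{proof}

Deleting a vertex from $X_i$, $\Omega_i$, and $V_i$ preserves (C3). Also, the ladder on a subsequence of $\Omega_i$ is obtained from the ladder on $\Omega_i$ by contracting columns into neighboring ones. This allows a pocket to absorb a part of the graph.

\begin{lemma}\label{absorb}
Let $F$ be a pocket of a chart of $G$, and let $G^*-I^*=G-I$, where $F\not\subseteq I$. Suppose that the neighbors of $I$ in $G$ and of $I^*$ in $G^*$ lie in $F\cup\att(F)\cup A$. Suppose also that $F^*:=(F\setminus I)\cup I^*$ is connected in $G^*$ and adjacent to every vertex of $\att(F)\setminus I$. Remove $I$ from all sets of the chart and give $F^*$ the type of $F$. The result is a chart of $G^*$ that agrees with the old one on $V(G)\setminus I$.
\end{lemma}

\begin{proof}
Every pocket other than $F$ either lies inside $I$ or is disjoint from $I\cup N(I)$. Hence the new bridges are some of the old bridges, unchanged, and $F^*$, whose attachment set is $\att(F)\setminus I$. Conditions (C1) and (C2) are immediate. Conditions (C3) and (C4) follow from the preceding remarks and Observation~\ref{star}.
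\end{proof}

\subsection{From charts to almost-embeddings}

The \emph{base graph} of a chart is the graph on $Q_0$ in which the attachments of each bridge of type $0$ form a clique. The ladders force each $\Omega_i$ to appear in the right order, up to a bounded number of breaks.

\begin{lemma}\label{runs}
Given a chart, one can find in linear time a drawing of its base graph in an admissible surface and at most $3g$ \emph{breaks}, which split the sequences $\Omega_i$ into intervals called \emph{runs}, with the following property. There are disjoint closed disks, one for each run, each meeting the drawing exactly in the vertices of its run, which lie in order on its boundary.
\end{lemma}

\begin{proof}
Embed the hub graph of (C4) by running Mohar's algorithm \cite{Moh} for each admissible surface. Call the 4-cycles between the second and third rows of the ladders \emph{squares}, and number them along each ladder. Take the non-facial squares whose numbers lie in one residue class modulo $3$. They are disjoint and induced, with no edges between them. Deleting them disconnects no component, because the first rows remain. By Observation~\ref{cutting} there are at most $g$ of them. So there are at most $3g$ non-facial squares, and we put a break at each.

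The faces bounded by the squares of a run form a disk, which degenerates to an edge if the run has one vertex. The edges to the first row leave this disk in order. Delete the edges and vertices added for the ladders, and thicken the union of the disk and the curves of those edges, keeping the first row on the boundary. Finally replace the hubs by cliques, using Observation~\ref{star}.
\end{proof}

\begin{proposition}[\cite{FFG}]\label{ffg}
For a fixed MSO formula with free vertex variables and structures of bounded treewidth, all satisfying tuples can be listed in time linear in the size of the structure plus the size of the output.
\end{proposition}

\begin{lemma}\label{realize}
There is $\kappa$, polynomial in $k+g$, with the following property. Given a chart of $G$ and a set $S$ of at most $8p$ vertices, one can compute in linear time:
\begin{itemize}
\item a tree decomposition of $G[A\cup Q\cup S]$ of adhesion at most $\kappa$, with $S$ in every bag;
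\item for each component $K$ of $G-(A\cup Q\cup S)$, a node whose bag contains $N(K)$;
\item for each node, a $\kappa$-almost-embedding, in an admissible surface, of its torso with $S$ and the sets $N(K)$ assigned to it made into cliques.
\end{itemize}
\end{lemma}

\begin{proof}
Fix $i$ and let $\Omega_i=(\omega_1,\dots,\omega_m)$. For $0<j<m$, consider the separations of $V_i$ of minimum order with $\omega_1,\dots,\omega_j$ on the left and $\omega_{j+1},\dots,\omega_m$ on the right. By submodularity they are closed under $(L,R),(L',R')\mapsto(L\cap L',R\cup R')$. Let $(L_j,R_j)$ be the one with the smallest left and largest right side. The same uncrossing gives $L_j\subseteq L_{j+1}$ and $R_j\supseteq R_{j+1}$. Put $L_m=R_0=X_i$, $T_j=L_j\cap R_j$ for $0<j<m$, and $T_0=T_m=\emptyset$. The sets $L_j\cap R_{j-1}$, for $j\in[m]$, form a path decomposition of $V_i$. Its restriction to $X_i^\circ:=\Omega_i\cup\bigcup_jT_j$ has the bags
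\[
B_j=T_{j-1}\cup T_j\cup\{\omega_j\},\qquad |B_j|\le2k+1 .
\]
If $\Omega_i$ is empty, put $X_i^\circ=\emptyset$. The relation $\{(x,\omega_j):x\in T_j\}$ has at most $km$ pairs. It is MSO-definable in $V_i$ equipped with the successor relation of $\Omega_i$, a structure of treewidth at most $k$. So Proposition~\ref{ffg} computes it in linear time.

The central bag is $A\cup S\cup Q_0\cup\bigcup_iX_i^\circ$. Each component $C$ of $V_i-X_i^\circ$ has all its $V_i$-neighbors in one $B_j$. Compute a tree decomposition of $V_i[C]$ of width at most $k$ \cite{Bod}, add these neighbors and $A\cup S$ to all its bags, and attach it to the central bag. These bags are small, and we declare all their vertices apices.

A component $K$ of $G-(A\cup Q\cup S)$ lies in a pocket $F$, so $N(K)\subseteq\att(F)\cup A\cup S$. The set $\att(F)$ is a clique of the base graph or of some $V_i$. If it meets one of the components $C$, assign $K$ to a small bag containing it. Otherwise assign $K$ to the central bag.

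Apart from $A\cup S$, the graph to be embedded at the central bag is now a subgraph of the union of the base graph and the cliques on the sets $B_j$. Use the drawing of Lemma~\ref{runs}. Take as apices $A\cup S$ and the sets $T_j$ at the breaks. The bags of different runs become disjoint, so each run gives a vortex. At most $|S|+3gk$ vertices $\omega_j$ have become apices. Merge the bag of each such vertex into a neighboring bag of its run. If a run loses all its vertices, move its bags to the apex set. All resulting bounds are polynomial in $k+g$.
\end{proof}

\subsection{Vortices and grids}

\begin{proposition}[\cite{Gro}]\label{ltw}
For every $c$ there is $\lambda$ with the following property. If a graph has a $c$-almost-embedding without apices in a surface of Euler genus at most $c$, then each of its minors of radius $r\ge1$ has treewidth at most $\lambda r$.
\end{proposition}

For a ground vertex $z$, let $X_z$ be the set of the other ground vertices that are attachments of a common bridge with $z$.

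\begin{lemma}\label{thin}
There is a constant $\ell_0$ such that the following holds for every chart of a graph $G$ and every model of the $\ell_0\times\ell_0$ grid in $G-A$. No set $X_i$ meets all branch sets, and neither does $X_z$ for a ground vertex $z$ outside the model.
\end{lemma}

\begin{proof}
Let $G_Q$ be the union of the base graph and the graphs $V_i$. If all branch sets meet $Q$, then their intersections with $Q$ form a grid model in $G_Q$.

In the drawing of Lemma~\ref{runs}, join the disks of consecutive runs by bands through at most $3g$ new handles, possibly twisted. Then each $\Omega_i$ lies in order on one disk. In the notation of the previous proof, take a path decomposition of width at most $k$ of each $V_i[L_j\cap R_{j-1}]$, add $B_j$ to its bags, and concatenate. If $\Omega_i$ is empty, take any such decomposition of $V_i$ and a new disk. Put a new isolated vertex on the disk for each bag not assigned to some $\omega_j$. Finally add to all these bags a new vertex $x_i$ adjacent to all of $X_i$.

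We obtain a supergraph of $G_Q$ to which Proposition~\ref{ltw} applies with a constant $c$. If the lemma fails, the grid together with $x_i$ or $z$ is a minor of radius $1$ and treewidth at least $\ell_0$. So $\ell_0=\lambda+1$ suffices.
\end{proof}

\section{Reducing a piece to the size of its boundary}\label{sec:reduce}

A \emph{piece} is a graph $P$ with an independent set $B$, its \emph{boundary}. The other vertices are \emph{interior}. A \emph{context} for $P$ is a graph $C$ with $V(C)\cap V(P)=B$. When we cut a piece out of a graph, the edges between boundary vertices go to the context.

\begin{definition}
A piece $P'$ with the same boundary as $P$ is a \emph{reduction} of $P$ if:
\begin{itemize}
\item[\rm(R1)] For every context $C$, if $C\cup P$ is $H$-minor-free, then so is $C\cup P'$.
\item[\rm(R2)] There is a \emph{lifting map} from labelings of $P'$ to labelings of $P$, keeping the labels of boundary vertices, with the following property. In every labeled context $C$, it turns a guided chart of $C\cup P'$ into a guided chart of $C\cup P$ that agrees with it on $V(C)$.
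\end{itemize}
\end{definition}

The lifting map does not depend on the context. Reductions compose, and replacing a piece inside $P$ by a reduction gives a reduction of $P$. All constructions in this section are effective. We will apply them only to pieces of constant size.

\subsection{Rings in flat walls}

We use the Flat Wall Theorem in the following form.

\begin{proposition}[\cite{RS13,KTW,DH}]\label{flat}
There is a constant $c$ such that every $H$-minor-free graph $G$ with $\tw(G)\ge cr$ has a set $Z_0$ of at most $c$ vertices, a set $K\subseteq V(G)\setminus Z_0$, and a 3-bounded set $Q$ in $G[K]$ with the following properties. The graph $\hub(G[K],Q)$ contains an $r$-wall and has a drawing in a closed disk. Every vertex of $K$ with a neighbor outside $K\cup Z_0$ is in $Q$ and is drawn on the boundary of the disk.
\end{proposition}

Let us explain the translation. By \cite{DH}, the graph $G$ has a wall of height $\Omega(\tw(G))$. By \cite{KTW}, a subwall of proportional height is flat after deleting a bounded set $Z_0$. Let $K$ be its compass and $Q$ the set of nodes of its rendition (see \cite{SST}). It remains to find a wall in the hub graph. No pocket contains a row, because a row is joined by disjoint paths to four pegs, and the pegs are in $Q$. So a union of a row and a column that meets a pocket contains one of its at most three neighbors. These unions therefore give a bramble of proportional order in the planar hub graph, and the planar grid theorem applies.

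\begin{proposition}[\cite{DFHT}]\label{rooted}
Let $U$ be a set of at least $\ell^4$ vertices of a square grid, all at distance at least $\ell$ from its boundary. Then the grid contains a model of the $\ell\times\ell$ grid in which every branch set meets $U$.
\end{proposition}

\begin{lemma}\label{rings}
For all $m$ and $\ell$ there is $c$ such that every $H$-minor-free piece $P$ with $\tw(P)\ge c\sqrt{|B|+1}$ contains the following: disjoint non-empty connected sets $R_0,\dots,R_m$ of interior vertices, called \emph{rings}, and a set $Z$ disjoint from them. With $Y_l:=R_0\cup\dots\cup R_l$, they satisfy:
\begin{itemize}
\item[\rm(Z1)] Every $Y_l$ is connected, and $N(Y_l)\subseteq R_{l+1}\cup Z$ for $l<m$. Every $z\in Z$ has a neighbor in each of $R_1,\dots,R_m$.
\item[\rm(Z2)] A set that meets $2\ell^4$ rings meets all branch sets of some model of the $\ell\times\ell$ grid in $P-Z$.
\item[\rm(Z3)] Let $j+s+2\le m$. Let $J$ be a graph with $P[Y_{j+s+2}]$ as an induced subgraph, in which $Y_{j+s+1}$ has no neighbor outside $Y_{j+s+2}$. Let $M\subseteq V(J)\setminus Y_{j+s+1}$. If $J-Y_j$ has a witness containing $M$, then so does $J$.
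\end{itemize}
\end{lemma}

\begin{proof}
Apply Proposition~\ref{flat}, and let $\Gamma$ be the component of the hub graph containing the wall. The \emph{content} of a vertex set of $\Gamma$ is obtained by replacing each hub by all its pockets. The content of a connected set with at least two vertices is connected in $P$.

View $\Gamma$ in the sphere. The \emph{disk} of a subwall is the closed disk bounded by its perimeter that contains it. There are $|B|+1$ subwalls of height $\Omega(c)$ whose disks are disjoint and avoid the boundary circle of the drawing. Choose one, $W$, whose disk has no vertex of $B$ in its content.

Suppose that $W$ has $\lambda$ concentric layers, and put $h=\lfloor\lambda/(2m+2)\rfloor$. For $0\le l\le m$, let $D_l$ be layer number $(l+1)h$, counted from the center. Let $Y_l$ be the content of the set of vertices outside the component of $\Gamma-V(D_l)$ that contains the perimeter of $W$. Put $R_0=Y_0$ and $R_l=Y_l\setminus Y_{l-1}$. Let $Z$ be the set of vertices of $Z_0$ adjacent to the content of the disk of $W$.

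If some $z\in Z$ has no neighbor in some $R_l$ with $l\ge1$, replace $W$ by a subwall of height $\Omega(h)$ whose disk lies strictly between $D_{l-1}$ and $D_l$, and start again. The new $Z$ is smaller, so this happens at most $|Z_0|$ times. For large $c$ we finish with $h\ge10\ell$.

In $\Gamma$, each vertex that contributes to $R_l$ has a path to the perimeter avoiding $D_{l-1}$. This path reaches $D_l$ before it leaves $Y_l$. Hence $R_l$ is connected, and the rest of (Z1) follows from the construction.

For (Z2), choose vertices of the given set in $\ell^4$ pairwise non-consecutive rings. The wall $W$ gives a model in $P-Z$ of a square grid whose branch sets are short segments of rows. Join each chosen vertex to this model by a shortest path inside its ring, and add the path to the branch set it reaches. As $h\ge10\ell$, these branch sets are distinct and at distance at least $\ell$ from the boundary of the grid. Apply Proposition~\ref{rooted}.

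For (Z3), let $J_0$ be the part of $\Gamma$ in the closed disk of $D_{j+s+1}$. Obtain $J'$ from $J$ by replacing the content of each hub of $J_0$ by that hub. Let $I$ be the set of vertices strictly inside $D_{j+1}$. Its content includes $Y_j$, so $J'-I$ is a minor of $J-Y_j$. By Lemma~\ref{minor} it has a witness containing $M$. By Lemma~\ref{insulation}, applied to $D_{j+1},\dots,D_{j+s+1}$, so does $J'$. Now restore the contents of the hubs using Lemma~\ref{replace}.
\end{proof}

\subsection{Deducing irrelevance from rings}

\begin{lemma}\label{irrelevant}
There is a constant $c_1\ge2$ such that every $H$-minor-free piece $P$ with $\tw(P)\ge c_1\sqrt{|B|+1}$ has an interior vertex $v$ for which $P-v$ is a reduction of $P$.
\end{lemma}

\begin{proof}
Put $\ell=(k+2)\ell_0$, $\rho=2\ell^4$, and $m=(k+k\rho+2)(s+7)$. Apply Lemma~\ref{rings} and pick $v\in R_0$. Condition (R1) is clear. For (R2), let $G=C\cup P$ and consider a guided chart of $G-v$. We will only delete elements from the sequences $\Omega_i$, so the old walks will guide the new chart.

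An $\ell\times\ell$ grid model contains an $\ell_0\times\ell_0$ grid model that avoids $A\cup\{v\}$. So (Z2) and Lemma~\ref{thin} give:
\begin{equation}\label{few}
\text{each $X_i$, and each $X_z$ with $z\in Z\cap Q$, meets fewer than $\rho$ rings.}
\end{equation}

\noindent\emph{Case 1: some ring $R_l$ with $l\ge1$ avoids $A\cup Q$.}
Then $R_l$ lies in a pocket $F$. By (Z1), every neighbor of $Y_{l-1}$ lies in $R_l$ or is adjacent to $R_l$. Hence Lemma~\ref{absorb} applies with $I=Y_{l-1}\setminus\{v\}$ and $I^*=Y_{l-1}$, and it gives the required chart.

\medskip\noindent\emph{Case 2: each of $R_1,\dots,R_m$ meets $A\cup Q$.}
At least $m-k$ of these rings avoid $A$ and meet $Q$. We claim that $Z\subseteq A$. Let $z\in Z\setminus A$. In each such ring, walk from a neighbor of $z$ to the first ground vertex. If $z$ lies in a pocket, these vertices are more than $k+1$ attachments of that pocket. If $z\in Q$, they are at least $\rho$ vertices of $X_z$ in different rings, contrary to \eqref{few}. This proves the claim.

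At most $k+k\rho$ rings meet $A\cup\bigcup_iX_i$. So there is $j\ge1$, with $j+s+6<m$, such that none of $R_j,\dots,R_{j+s+6}$ does. Take the least such $j$ and call these rings the \emph{band}. A pocket that meets a ring of the band has an attachment in that ring. Hence every bridge that meets the band or has an attachment in it is of type $0$. Since $Z\subseteq A$, every bridge of another type lies, with its attachments, either inside $Y_{j-1}$ or outside $Y_{j+s+6}$.

Remove $Y_j$ from $A$ and from all $X_i$ and $\Omega_i$. Each $V_i$ becomes $V_i-Y_j$, so (C1) and (C3) hold. Let $J$ consist of the old surface graph without $Y_j$ and without its ladders, the graph $P[Y_{j+1}]$, and ladders on the new sequences. Then $J-Y_j$ is a minor of the old surface graph. Let $M$ consist of $Q_0\setminus Y_{j+s+1}$ and the vertices of the new ladders. By Lemma~\ref{minor}, the graph $J-Y_j$ has a witness containing $M$. By (Z3), so does $J$.

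Let $U$ be the component of $J-M$ containing $Y_{j+s+1}$. It consists of this set and the old pockets that meet it or are adjacent to it. A pocket meets at most three rings of the band, so $U\subseteq Y_{j+s+4}$. All other components of $J-M$ are old pockets of type $0$. Choose an inclusion-minimal $Q_U\subseteq U$ such that every component of $P[U\setminus Q_U]$ has at most three neighbors outside $Z$. Then $M\cup Q_U$ is a minimal 3-bounded set containing $M$. By Lemma~\ref{minimal} it is a witness for $J$.

Take $(Q\setminus Y_{j+s+1})\cup Q_U$ as the new ground set and give type $0$ to all new bridges. Their attachments lie in $Y_{j+s+5}$, which avoids the new sets $X_i$, so (C2) holds. The new surface graph is $J$, so (C4) holds. No pocket that meets $V(C)$ has changed.

\medskip
The choice of the case and all changes depend only on the labels in $P-v$. So they define a lifting map.
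\end{proof}

\subsection{Bounding the size}

\begin{lemma}\label{protrusion}
For every $\eta$ there is $c_2$ such that every piece with $|B|\le\eta$, treewidth at most $\eta$, and more than $c_2$ vertices has a reduction with fewer vertices.
\end{lemma}

\begin{proof}
Choose a quantifier rank large enough for three statements: the sentence of Lemma~\ref{mso}, ``$H$ is a minor'', and ``$x$ and $y$ are joined by a path with no inner vertex in $A\cup Q$''. Consider MSO types of this rank of labeled pieces, with the boundary vertices as constants. There are finitely many, and the type of a labeled piece determines its behavior in every labeled context \cite{CE}. The \emph{signature} of a piece is the set of types of all its labelings.

Let $P'$ have the same signature as $P$. Map each labeling of $P'$ to a labeling of $P$ of the same type. This preserves the boundary labels and validity in every context. By the third statement, applied to boundary vertices, the two charts agree on the context. The second statement gives (R1). So $P'$ is a reduction of $P$.

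Signatures are also compatible with gluing. Take a binary tree decomposition of $P$ with $B$ added to all bags. If $P$ exceeds a computable bound, then two nested subtrees define pieces with the same signature and different numbers of vertices. Replacing the larger by the smaller gives $P'$.
\end{proof}

\begin{lemma}\label{linear}
There is a constant $\alpha$ such that every $H$-minor-free piece has a reduction with at most $\alpha(|B|+1)$ vertices.
\end{lemma}

\begin{proof}
Put $\beta=30c_1$. Choose $b_0$ so that $b-\beta\sqrt b\ge1$ and $2c_1\sqrt b\le b/12$ for all $b\ge b_0/3$. Let $\eta=\lceil b_0+c_1\sqrt{b_0+1}\rceil$, and take $c_2$ from Lemma~\ref{protrusion}. Apply Lemmas~\ref{irrelevant} and~\ref{protrusion} to pieces inside the given one for as long as possible. Call a piece \emph{irreducible} if no such step is possible. Pieces inside an irreducible piece are irreducible.

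An irreducible piece with $b$ boundary vertices has treewidth less than $c_1\sqrt{b+1}$. If $b\le b_0$, it therefore has at most $c_2$ vertices. We prove by induction that for $b\ge b_0/3$ it has at most $c_2(b-\beta\sqrt b)$ vertices.

Let $b>b_0$. The treewidth bound gives a separation $(L,R)$ of order at most $2c_1\sqrt b$ with at most $2b/3$ boundary vertices in each of $L\setminus R$ and $R\setminus L$. Consider the pieces on $L$ and on $R$, with $L\cap R$ added to their boundaries. Their boundary sizes satisfy $b/3\le b_1,b_2\le3b/4$ and $b_1+b_2\le b+4c_1\sqrt b$. Since $\sqrt{b_1}+\sqrt{b_2}\ge1.15\sqrt b$, the number of vertices is at most
\[
c_2\bigl(b+4c_1\sqrt b-1.15\,\beta\sqrt b\bigr)\le c_2\bigl(b-\beta\sqrt b\bigr).\qedhere
\]
\end{proof}

\section{Finding a balanced chart in linear time}\label{sec:one}

\subsection{Cutting a graph into small pieces}

The next lemma uses a known greedy argument; compare \cite{HKNO}.

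\begin{lemma}\label{divide}
For every $\varepsilon\in(0,1)$ there is $r\ge1/\varepsilon$ with the following property. In an $n$-vertex $H$-minor-free graph $G$, one can find in linear time a set $B$ of at most $\varepsilon n$ vertices such that every component of $G-B$ has at most $r$ vertices, all of degree at most $r$ in $G$.
\end{lemma}

\begin{proof}
Move to $B$ the vertices of degree above a constant $\Delta$, chosen so that there are at most $\varepsilon n/2$ of them. Let $G'$ be any non-empty subgraph of the rest. By the separator theorem \cite{AST}, deleting at most $\varepsilon|G'|/(4\Delta)$ vertices from $G'$ leaves components of size at most a constant $r$, which we take to be at least $\max\{\Delta,1/\varepsilon\}$. By averaging, one of them, $C$, has at most $\varepsilon|C|/2$ neighbors in $G'$.

So we may repeatedly choose a connected set $C$ with at most $r$ vertices and at most $\varepsilon|C|/2$ neighbors, move its neighbors to $B$, and discard it. Testing whether a vertex lies in such a set takes constant time. After each step, only vertices within distance $r$ of the removed ones need a new test.
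\end{proof}

\begin{lemma}\label{groups}
Let $G$ be an $n$-vertex $H$-minor-free graph in which every component of $G-B$ has at most $r$ vertices. In linear time one can partition these components into \emph{groups} of at most $tr$ vertices each, so that all components in a group $I$ have the same neighborhood $\partial I$ and
\[
\sum_I(|\partial I|+1)=\Oc(|B|+n/r+1).
\]
The constants do not depend on $r$.
\end{lemma}

\begin{proof}
Sort the components into classes by neighborhood, using radix sort. Contracting the components gives an $H$-minor-free graph. In such a graph, the vertices outside $B$ have $\Oc(|B|+1)$ distinct neighborhoods in $B$ \cite{Gaj}. By sparsity, the sizes of the distinct neighborhoods also sum to $\Oc(|B|+1)$.

Since $K_{t,t}$ contains $H$ as a minor, a class with at least $t$ neighbors has fewer than $t$ components. Make it one group. Split every other class into groups of at most $2r$ vertices, all but one of which have at least $r$ vertices. This creates at most $n/r$ additional groups, each with fewer than $t$ neighbors.
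\end{proof}

We regard a group $I$ as a piece with interior $I$ and boundary $\partial I$.

\subsection{Shrinking and lifting}

\begin{lemma}\label{compress}
Given an $H$-minor-free piece $P$ with boundary $B$, one can compute a reduction with $\Oc(|B|+1)$ vertices in time $\Oc(|P|)$. Its lifting map can be evaluated in time $\Oc(|P|)$.
\end{lemma}

\begin{proof}
We work in rounds. Let $n$ be the current number of vertices. Add $B$ to the set given by Lemma~\ref{divide} and form groups. Each group is a piece of constant size, so we can replace it in constant time by the reduction of Lemma~\ref{linear} and record the lifting map. At most $c(\varepsilon n+|B|+1)$ vertices remain, where $c$ does not depend on $\varepsilon$. With $\varepsilon=1/(4c)$, each round halves the piece until $n\le4c(|B|+1)$. The total time is a geometric sum. To lift, apply the recorded maps in reverse order.
\end{proof}

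\begin{lemma}\label{balanced}
Given an $H$-minor-free graph $G$ with non-negative integer vertex weights whose total $W$ fits in $\Oc(1)$ words, one can compute in time $\Oc(|G|)$ a guided chart in which every pocket has weight at most $3W/4$.
\end{lemma}

\begin{proof}
Perform rounds as above, with empty boundary and two changes. In a round on $n$ vertices, add to the set $B$ of Lemma~\ref{divide} the at most $\varepsilon n$ vertices of weight above $W/(\varepsilon n)$. Every group then has weight at most $\delta_n:=trW/(\varepsilon n)$. Also, choose an \emph{anchor} vertex in each group, move the weight of the group to it, and add it to the boundary before reducing. Interior vertices of the reductions get weight $0$. For small $\varepsilon$, each round still halves the graph.

Stop when at most $n_0$ vertices remain, for a constant $n_0$ chosen below. The remaining graph is $H$-minor-free by (R1). Find the chart of Lemma~\ref{exist} by exhaustive search and lift it.

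We claim that undoing a round on $n$ vertices raises the maximum pocket weight by at most $p\delta_n$. Let $F$ be a pocket after lifting. If $F$ avoids $B$, it lies in one group and has weight at most $\delta_n$. Otherwise some pocket $F'$ before lifting contains the same vertices of $B$ and the same anchors. The weight of $F$ exceeds that of $F'$ by at most the weight of the groups $I$ that meet $F$ and have their anchor outside $F$. For such a group, $F$ contains a vertex of $\partial I$. So the component of the anchor is adjacent to a vertex of $F$ without being contained in $F$, and thus it contains a neighbor of $F$. There are at most $p$ such groups, which proves the claim.

The total increase is at most $2ptrW/(\varepsilon n_0)$. This is at most $W/12$ for large $n_0$.
\end{proof}

\section{Building the whole tree}\label{sec:tree}

\subsection{The recursion}

A \emph{subproblem} is a connected set $K\subseteq V(G)$ such that $S:=N(K)$ has at most $8p$ vertices. Let $G_K$ be the graph on $K\cup S$ formed by the edges with an end in $K$. The initial subproblems are the components of $G$.

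A \emph{step} on $K$ takes a chart of $G_K$ and applies Lemma~\ref{realize} to it and $S$. The components $K'$ of $G_K-(A\cup Q\cup S)$ are the \emph{children} of $K$. The tree later built for $K'$ is attached to the node assigned to $K'$, with adhesion set $N(K')$. Lemma~\ref{realize} has already made all these sets into cliques. So, when no subproblem is left, we have the output required by Theorem~\ref{main}.

We alternate two kinds of steps, beginning with the first. Both use a chart in which every pocket has at most $3/4$ of the total weight.
\begin{itemize}
\item A \emph{boundary step} gives weight $1$ to the vertices of $S$ and weight $0$ to the others.
\item A \emph{size step} uses a weight function $\mu$ on $K$ and weight $0$ on $S$.
\end{itemize}
A child $K'$ inside a pocket $F$ satisfies $N(K')\subseteq N(F)\cup(S\cap F)$. So $|N(K')|\le p+6p$ after a boundary step, and $|N(K')|\le p+7p$ after the following size step. Hence the children are subproblems.

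We call the version with $\mu\equiv1$ the \emph{plain recursion}. By Lemma~\ref{balanced} it runs in time $\Oc(|K|\log(|K|+1))$. Each size step uses up a vertex of its subproblem, so the output has size $\Oc(|K|)$.

\subsection{Running the recursion on a compressed graph}

\begin{proposition}[{\cite[Theorem 23]{HR}}]\label{rdiv}
Let $G$ be an $n$-vertex graph excluding a fixed minor, and let $r=\Omega(\log n)$. In linear time one can split $G$ into $\Oc(n/r)$ edge-disjoint subgraphs, each with at most $r$ vertices, of which $\Oc(r^{2/3}\log^{1/3}n)$ also lie in other subgraphs.
\end{proposition}

\begin{lemma}\label{top}
Given a subproblem $K_0$ with $n$ vertices, one can perform steps in total time $\Oc(n)$ so that every remaining subproblem $K$ has $\Oc(\log^8(n+1))$ vertices and its graph $G_K$ is available.
\end{lemma}

\begin{proof}
We may assume that $n$ is large. Apply Proposition~\ref{rdiv} to $G_{K_0}$ with $r=\lceil\log^4n\rceil$. Let $B$ consist of the shared vertices and $N(K_0)$. Then $|B|=\Oc(n/\log n)$, and each component of $G_{K_0}-B$ has at most $r$ vertices. Form groups by Lemma~\ref{groups}. For each group $I$, compute once a reduction of size $\Oc(|\partial I|+1)$ by Lemma~\ref{compress}. This takes time $\Oc(n)$.

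For $b\in B$, let $\mu(b)$ be one plus the number of groups adjacent to $b$. Let $\mu=0$ elsewhere. The total weight is $\Oc(n/\log n)$. Call a subproblem $K$ \emph{large} if $\mu(K)>r$. We perform steps only on large subproblems. Any other subproblem lies in one group, or is covered by its vertices in $B$ and the groups adjacent to them. So it has $\Oc(r^2)$ vertices.

\medskip\noindent\emph{Representation.}
Let $K$ be large, and let $I$ be a group that meets $K$. Since $K$ is connected and meets $B$, it contains a vertex of $\partial I$. This vertex is adjacent to every component of $I$. Hence either $I\subseteq K$, in which case we call $I$ \emph{whole}, or $I$ contains a vertex of $S$. There are at most $8p$ groups of the second kind.

We represent $K$ by the graph $\widehat G_K$ obtained from $G_K$ by replacing all whole groups by their reductions. It is $H$-minor-free by (R1). For a whole group, $\partial I$ has at least one vertex in $K$ and at most $8p$ vertices outside $K$. Therefore
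\[
|\widehat G_K|=\Oc(\mu(K)+r)=\Oc(\mu(K)).
\]

\noindent\emph{One step.}
Apply Lemma~\ref{balanced} to $\widehat G_K$, with the weights of a boundary step or a size step. All weighted vertices lie outside the whole groups. Call a whole group $I$ \emph{closed} if there is a pocket $F$ that contains a vertex of $\partial I\setminus S$ and satisfies $\partial I\subseteq F\cup\att(F)\cup A$. Otherwise call it \emph{open}.

Restore each open group using its lifting map. Then replace the interior of the reduction of each closed group $I$ by a single vertex adjacent to all of $\partial I$, using Lemma~\ref{absorb}. The walks are no longer needed at this point. All charts in this sequence agree outside the whole groups. So the weights of the pockets, and the status of each group as open or closed, do not change.

Apply Lemma~\ref{realize} to the resulting chart. Its output is valid for $G_K$. Indeed, every component of a closed group $I$ is adjacent to all of $\partial I$, and $\partial I$ has a vertex outside $A\cup Q\cup S$. So restoring $I$ enlarges one child and changes no neighborhood of a child. Finally, build the representations of the children. In a large child, replace the vertex standing for a closed group by the stored reduction. In any other child, replace it by the group itself.

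\medskip\noindent\emph{Running time.}
The step takes time $\Oc(\mu(K))$ plus time linear in the sizes of the groups restored. Suppose that $I$ is whole in a large child $K'$, and let $F\supseteq K'$ be the pocket. Then $K'$ contains a vertex of $\partial I\setminus S$, and $\partial I\subseteq F\cup N(F)$. So $I$ was closed. Hence a restored group is never again whole in a large subproblem, and all restorations together cost $\Oc(n)$.

Every two steps multiply $\mu$ by at most $3/4$, so the depth is $\Oc(\log n)$. Subproblems at the same depth are disjoint. The remaining cost is therefore $\Oc(\log n)\cdot\Oc(n/\log n)=\Oc(n)$.
\end{proof}

\subsection{Wrap-up: proof of Theorem~\ref{main}}

\begin{proof}[Proof of Theorem~\ref{main}]
Apply Lemma~\ref{top} to each component of $G$, and then to each remaining subproblem, starting each time with a boundary step. This takes time $\Oc(n)$. The subproblems now left are disjoint, and their graphs have at most $h=\Oc((\log\log n)^8)$ vertices.

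Number the vertices of each such graph and encode it by its adjacency matrix, with $S$ marked. For $n$ above a constant, a code fits in one word and is built in time linear in the size of the graph. There are $2^{\Oc(h^2)}=n^{o(1)}$ possible codes. Run the plain recursion once for each code that occurs, and store the answer in a table. Copying the answer to a subproblem $K$ takes time $\Oc(|K|)$. Finally, join the trees of the components of $G$ by edges with empty adhesion sets.

The total time is $\Oc(n)$. All structural bounds come from Lemma~\ref{realize}. They are polynomial in $k+g$, and hence in $t$.
\end{proof}

\section{Open problems and research directions}

\paragraph{The parametric dependence.}
Our function $f$ is dominated by the MSO types in Lemma~\ref{protrusion}. Can the decomposition be found in time $2^{\mathrm{poly}(t)}\cdot n$? This would combine our dependence on $n$ with the dependence on $t$ in \cite{GSW}.

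\paragraph{Beyond excluded minors.}
Grohe and Marx \cite{GM} extended the structure theorem to graphs excluding a topological minor. These include bounded-degree expanders, for which Lemma~\ref{divide} fails. We ask whether their decomposition can also be computed in linear time.

\begin{thebibliography}{99}\small
\bibitem{AST} N. Alon, P. Seymour, R. Thomas. A separator theorem for nonplanar graphs. \emph{J. Amer. Math. Soc.} 3, 1990.
\bibitem{ACPS} S. Arnborg, B. Courcelle, A. Proskurowski, D. Seese. An algebraic theory of graph reduction. \emph{J. ACM} 40, 1993.
\bibitem{BST} J. Baste, I. Sau, D. M. Thilikos. Hitting minors on bounded treewidth graphs. IV. An optimal algorithm. \emph{SIAM J. Comput.} 52, 2023.
\bibitem{Bod} H. L. Bodlaender. A linear-time algorithm for finding tree-decompositions of small treewidth. \emph{SIAM J. Comput.} 25, 1996.
\bibitem{BvA} H. L. Bodlaender, B. van Antwerpen-de Fluiter. Reduction algorithms for graphs of small treewidth. \emph{Inform. and Comput.} 167, 2001.
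\bibitem{BFL} H. L. Bodlaender, F. V. Fomin, D. Lokshtanov, E. Penninkx, S. Saurabh, D. M. Thilikos. (Meta) Kernelization. \emph{J. ACM} 63, 2016.
\bibitem{CE} B. Courcelle, J. Engelfriet. \emph{Graph Structure and Monadic Second-Order Logic}. Cambridge University Press, 2012.
\bibitem{DFHT} E. D. Demaine, F. V. Fomin, M. Hajiaghayi, D. M. Thilikos. Bidimensional parameters and local treewidth. \emph{SIAM J. Discrete Math.} 18, 2004.
\bibitem{DH} E. D. Demaine, M. Hajiaghayi. Linearity of grid minors in treewidth with applications through bidimensionality. \emph{Combinatorica} 28, 2008.
\bibitem{DHK05} E. D. Demaine, M. Hajiaghayi, K. Kawarabayashi. Algorithmic graph minor theory: decomposition, approximation, and coloring. FOCS 2005.
\bibitem{DHK11} E. D. Demaine, M. Hajiaghayi, K. Kawarabayashi. Contraction decomposition in $H$-minor-free graphs and algorithmic applications. STOC 2011.
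\bibitem{DKMW} R. Diestel, K. Kawarabayashi, T. M\"uller, P. Wollan. On the excluded minor structure theorem for graphs of large tree-width. \emph{J. Combin. Theory Ser. B} 102, 2012.
\bibitem{FFG} J. Flum, M. Frick, M. Grohe. Query evaluation via tree-decompositions. \emph{J. ACM} 49, 2002.
\bibitem{GT} H. N. Gabow, R. E. Tarjan. A linear-time algorithm for a special case of disjoint set union. \emph{J. Comput. System Sci.} 30, 1985.
\bibitem{Gaj} J. Gajarsk\'y et al. Kernelization using structural parameters on sparse graph classes. \emph{J. Comput. System Sci.} 84, 2017.
\bibitem{GKST} P. A. Golovach, S. G. Kolliopoulos, G. Stamoulis, D. M. Thilikos. Finding irrelevant vertices in linear time on bounded-genus graphs. SODA 2025; arXiv:1907.05940.
\bibitem{GSW} M. Gorsky, M. T. Seweryn, S. Wiederrecht. Polynomial bounds for the Graph Minor Structure Theorem. arXiv:2504.02532, 2025.
\bibitem{Gro} M. Grohe. Local tree-width, excluded minors, and approximation algorithms. \emph{Combinatorica} 23, 2003.
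\bibitem{GKR} M. Grohe, K. Kawarabayashi, B. Reed. A simple algorithm for the graph minor decomposition: logic meets structural graph theory. SODA 2013.
\bibitem{GM} M. Grohe, D. Marx. Structure theorem and isomorphism test for graphs with excluded topological subgraphs. \emph{SIAM J. Comput.} 44, 2015.
\bibitem{HJ} M. Hajiaghayi, M. JafariRaviz. Graph minor decomposition in almost-linear time. arXiv:2612.02453, 2026.
\bibitem{HKNO} A. Hassidim, J. A. Kelner, H. N. Nguyen, K. Onak. Local graph partitions for approximation and testing. FOCS 2009.
\bibitem{HR} J. Holm, E. Rotenberg. Good $r$-divisions imply optimal amortised decremental biconnectivity. STACS 2021; arXiv:1808.02568.
\bibitem{KTW} K. Kawarabayashi, R. Thomas, P. Wollan. A new proof of the flat wall theorem. \emph{J. Combin. Theory Ser. B} 129, 2018.
\bibitem{KW} K. Kawarabayashi, P. Wollan. A simpler algorithm and shorter proof for the graph minor decomposition. STOC 2011.
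\bibitem{KPS} T. Korhonen, Mi. Pilipczuk, G. Stamoulis. Minor containment and disjoint paths in almost-linear time. FOCS 2024.
\bibitem{Lag} J. Lagergren. Upper bounds on the size of obstructions and intertwines. \emph{J. Combin. Theory Ser. B} 73, 1998.
\bibitem{Moh} B. Mohar. A linear time algorithm for embedding graphs in an arbitrary surface. \emph{SIAM J. Discrete Math.} 12, 1999.
\bibitem{MT} B. Mohar, C. Thomassen. \emph{Graphs on Surfaces}. Johns Hopkins University Press, 2001.
\bibitem{RS13} N. Robertson, P. D. Seymour. Graph minors. XIII. The disjoint paths problem. \emph{J. Combin. Theory Ser. B} 63, 1995.
\bibitem{RS16} N. Robertson, P. D. Seymour. Graph minors. XVI. Excluding a non-planar graph. \emph{J. Combin. Theory Ser. B} 89, 2003.
\bibitem{SST} I. Sau, G. Stamoulis, D. M. Thilikos. A more accurate view of the Flat Wall Theorem. \emph{J. Graph Theory}, 2024.
\bibitem{TW} D. M. Thilikos, S. Wiederrecht. The Graph Minor Structure Theorem through bidimensionality. arXiv:2306.01724.
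\bibitem{Tho} C. Thomassen. A simpler proof of the excluded minor theorem for higher surfaces. \emph{J. Combin. Theory Ser. B} 70, 1997.
\end{thebibliography}

\appendix
\section{Appendix. Proof of Lemma~\ref{exist}}\label{app}

We use the Local Structure Theorem \cite[(3.1)]{RS16} as formulated in \cite[Theorem 1]{DKMW}. The polynomial bound is due to \cite[Section 15]{GSW}, where the theorem is phrased in terms of meshes and vortex depth.

\begin{proposition}\label{lst}
There is $d\ge3$, polynomial in $t$, with the following property. Let $\mathcal T$ be a tangle of order at least $d$ in an $H$-minor-free graph $G$. Then there are a set $A$ of at most $d$ vertices and edge-disjoint graphs with $G-A=G_0\cup\dots\cup G_r$ such that:
\begin{itemize}
\item $G_0$ is drawn in an admissible surface, and $G_i\cap G_j\subseteq G_0$ for $i\ne j$. There are closed disks $\Delta_1,\dots,\Delta_r$ with disjoint interiors, where $\Delta_i$ meets the drawing exactly in $\Omega_i=V(G_0\cap G_i)$, on its boundary.
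\item For some $v\le d$, the graphs $G_1,\dots,G_v$ are disjoint. Each of them has a path decomposition of adhesion at most $d$ whose bags are indexed by $\Omega_i$ in boundary order, each bag containing its index. For $i>v$, we have $|\Omega_i|\le3$.
\item No $G_i$ with $i\ge1$ contains the large side of a separation in $\mathcal T-A$.
\end{itemize}
\end{proposition}

\begin{proof}[Proof of Lemma~\ref{exist}]
Put $a=d+(2d+1)(g+d)$ and $k=a+3d+2$. Call a set \emph{heavy} if its weight exceeds $2W/3$, and \emph{light} otherwise. If deleting some set of at most $k$ vertices leaves only light components, take it as $A$, with $Q=\emptyset$. So assume that every such deletion leaves a heavy component. Orient each separation of order at most $k$ towards the heavy component. Each small side has weight below $W/3$, so this is a tangle, and Proposition~\ref{lst} applies. We will simplify its outcome until the walks can be read off the faces.

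\medskip\noindent\emph{Configurations.}
A \emph{configuration} consists of the following.
\begin{itemize}
\item A connected surface $\Sigma$ that becomes admissible when its boundary circles, the \emph{cuffs}, are capped.
\item Sets $A$ and $Q$, sets $\Omega_i\subseteq X_i$ for each cuff $i$, and types of bridges, as in a chart, such that (C2) holds and every pocket is light.
\item A drawing, in the interior of $\Sigma$, of the hub graph $\Gamma$ formed by $Q_0$ and the bridges of type $0$. Each vertex of $\Omega_i$ is joined to cuff $i$ by a curve, its \emph{tether}, which ends at its \emph{foot}. The tethers are disjoint and otherwise avoid $\Gamma$.
\item For each $x\in X_i$, a non-empty closed connected subset of cuff $i$, its \emph{interval}. It contains the foot of $x$ if $x\in\Omega_i$. The intervals of the attachments of each bridge of type $i$ have a common point. Every point lies in at most $2d+1$ intervals. Outside a finite set of \emph{special} points, which includes the feet, every point lies in at most $d$ intervals.
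\end{itemize}
With $\chi_0=2-g-d$, we also require $\chi(\Sigma)\ge\chi_0$ and $|A|\le d+(2d+1)(\chi(\Sigma)-\chi_0)$. Thus $|A|\le a$, and there are at most $g+d$ cuffs.

A configuration exists. Let $Q$ consist of $V(G_0)$ and the intersections of consecutive bags of $G_1,\dots,G_v$. Make a cuff inside each of $\Delta_1,\dots,\Delta_v$. The interval of a vertex runs from the foot of its first bag to the foot of its last bag. The bridges in the other $G_i$ get type $0$ and are drawn using Observation~\ref{star}. A heavy pocket, with its at most $2d+1$ attachments, would be a large side contained in some $G_i$ with $i\ge1$. So all pockets are light.

Choose a configuration with $\chi(\Sigma)$ maximum and, subject to this, with $|V(\Gamma)|+|E(\Gamma)|$ minimum.

\medskip\noindent\emph{Arcs.}
An \emph{arc} is a simple curve through the interior of $\Sigma$ between two non-special boundary points that meets $\Gamma$ and the tethers in at most one point, which must be a ground vertex $u$. Let $T$ consist of $u$, if it exists, and the vertices whose intervals contain an end of the arc. Then $|T|\le2d+1$.

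Cutting along the arc leaves one or two \emph{sides}. Each vertex of $Q\setminus T$ belongs to one side, according to its position or its interval. No bridge has attachments outside $T$ on two different sides. The heavy component of $G-(A\cup T)$ is not a pocket, so it contains ground vertices. These all belong to one side, the \emph{heavy side}. The other side, if any, is the \emph{light side}.

\medskip\noindent\emph{Claim 1: every arc has a light side, and it is a disk.}

Cutting raises the total Euler characteristic by one. A connected surface with non-empty boundary that is not a disk has Euler characteristic at most $0$. So, if the claim fails, the heavy side has Euler characteristic at least $\chi(\Sigma)+1$. Keep only this side, move $T$ to $A$, and remove from $Q$ the vertices of the light side. The remaining intervals avoid the ends of the arc, so they are intervals of the new cuffs. Every new pocket is a light component of $G-(A\cup T)$ and has no attachments. The capped surface is still admissible, since it is unchanged or arises by cutting along a closed curve and capping. This contradicts the maximality of $\chi(\Sigma)$.\hfill$\diamond$

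\medskip\noindent\emph{Claim 2: unless $u$ exists and has its tether on the heavy side, the light side contains no edge of $\Gamma$ and no vertex of $\Gamma$ other than $u$.}

Otherwise delete the light disk, pushing the new stretch of the cuff slightly away from $u$. Remove from $Q$ the vertices of $Q\setminus T$ that belong to the light side. Vertices of $T\setminus\{u\}$ that were drawn there stay in $X_i$ but leave $\Omega_i$ and $\Gamma$.

Choose a special point $o$ on the new stretch. Extend each interval through an end of the arc along the new stretch up to $o$. If $u$ exists, put it in $\Omega_i$ with a tether to $o$, and give it the interval $\{o\}$ unless its interval has just been extended.

The bridges on the light side are replaced by bridges with all attachments in $T$. Give them the type of this cuff; the intervals of $T$ share the point $o$. New pockets are light components of $G-(A\cup T)$. The point $o$ lies in at most $2d+1$ intervals, and the other new points lie in at most $d$. We have a configuration with the same $\chi(\Sigma)$ and a smaller $\Gamma$, a contradiction.\hfill$\diamond$

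\medskip
Consider the faces of the drawing formed by $\Gamma$ and the tethers. Call a corner at a vertex \emph{exposed} if its face meets a cuff.

\medskip\noindent\emph{Claim 3: every ground vertex $u$ of $\Gamma$ has at most two exposed corners.}

If $u$ has no tether and two exposed corners, then an arc through these corners has an edge at $u$ on each side. This contradicts Claims 1 and 2.

Now suppose that $u$ has a tether and an exposed corner that is not next to the tether. Follow a curve from a cuff through this corner to $u$, and continue closely along the tether on its left or on its right. The two arcs cut $\Sigma$ into the same two parts, except for a thin strip containing the tether. The same part is heavy for both arcs. To see this, delete $A$ and all vertices whose intervals contain the foot of $u$ or the common end of the arcs. This set has at most $k$ vertices, and it contains both sets $T$ and all vertices belonging to the strip. Its heavy component lies in the heavy components for both arcs. So one of the arcs has the tether on its light side. It also has an edge at $u$ on each side, contrary to Claim 2.\hfill$\diamond$

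\medskip\noindent\emph{The chart.}
Order each $\Omega_i$ by its feet, starting at a non-special point. Let $\omega,\omega'$ be consecutive. Start at the foot of $\omega$ and follow its tether. Continue along the boundary of the face that contains the stretch of the cuff between the two feet, until a tether leads back to a cuff. A curve running alongside is an arc that avoids $\Gamma$. By Claims 1 and 2 it cuts off a disk with no vertex of $\Gamma$, and hence with no foot. So the last tether is that of $\omega'$, and we have a walk in $\Gamma$ from $\omega$ to $\omega'$.

Concatenate these walks. They use only exposed corners, each at most once. So every ground vertex is visited at most twice, by Claim 3, and every hub at most three times. Replace each visit to a hub by a path through one of its pockets. This gives the required walk in $G$.

Conditions (C1) and (C2) hold by construction. For (C3), cutting a cuff at two non-special points gives separations of $V_i$ of order at most $2d$. For the pathwidth bound, move along the cuff. Take as a bag the vertices whose intervals contain the current point or the starting point, together with the last vertex of $\Omega_i$ whose foot was passed. These bags have size at most $3d+2$. For (C4), cap the cuffs and draw each ladder along the tethers and inside its cap.
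\end{proof}

\end{document}
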